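\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{defi}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\DeclareMathOperator{\wcol}{wcol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\poly}{poly}

\title{Every Minor-Closed Property is Testable Without a Degree Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a graph with $n$ vertices and arbitrary degrees, and suppose that $G$ stays non-planar whenever an $\eps$-fraction of its edges is deleted. We show that an algorithm which can sample random edges distinguishes $G$ from all planar graphs with a number of queries depending only on $\eps$. The same holds for every minor-closed property. Benjamini, Schramm and Shapira proved this for graphs of bounded degree.

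We also show that without random edges, if $G$ has $\Omega(n)$ edges, then $O_\eps(\sqrt n)$ queries suffice to find a forbidden minor. This is optimal. It answers the question of those authors about graphs of bounded average degree, and it proves their conjecture on one-sided testing, with no logarithmic factors and no degree bound. The best earlier one-sided bound was $n^{1/2+o(1)}$, for bounded degrees.
\end{abstract}

\section{Introduction}

How much of a graph must one inspect to decide whether it is planar or far from planar? If the degrees are bounded, then a portion of constant size is enough, by a theorem of Benjamini, Schramm and Shapira \cite{BSS}. Their proof and its later improvements use the fact that such a planar graph falls into pieces of bounded size once a few edges are removed. This fails for general planar graphs, as a star or $K_{2,n}$ shows. We prove that the theorem nevertheless remains true for all graphs, provided that the tester can start from a random edge. We also determine the dependence on $n$ when it cannot.

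\subsection{Background on testing general graphs}

The input is a simple graph $G$ on the vertex set $V=[n]$, with $m$ edges. The algorithm knows $n$. A \emph{degree query} returns the degree of a given vertex, a \emph{neighbor query} returns the $i$th neighbor of a given vertex, and a \emph{random-edge query} returns a uniformly random edge. Following \cite{PR}, we call $G$ \emph{$\eps$-far} from a property $\cP$ if more than $\eps m$ edges must be added or deleted to obtain a graph in $\cP$. A \emph{tester} accepts the graphs in $\cP$ and rejects the $\eps$-far graphs, each with probability at least $2/3$. It is \emph{one-sided} if it never rejects a graph in $\cP$.

In the bounded degree model of Goldreich and Ron \cite{GR}, degrees are at most $d$ and a graph is far if $\eps dn$ changes are needed. Such a graph is $\eps$-far in our sense and has $m\ge\eps dn$, so its edges can be sampled by ordinary queries. Random-edge queries therefore add no power in that model.

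\subsection{Minor-closed properties and the main results}

A property is \emph{minor-closed} if it is preserved by deleting vertices, deleting edges and contracting edges. Planarity, bounded genus and bounded tree-width are examples. Throughout, implicit constants and the degrees of polynomials may depend on the property, and on nothing else.

\begin{theorem}[Main Result]\label{t.main}
Every minor-closed property can be tested in arbitrary graphs with $2^{2^{\poly(1/\eps)}}$ degree, neighbor and random-edge queries. In particular, the number of queries does not depend on the size of the graph or on its degrees.
\end{theorem}

Section 5 of \cite{BSS} asks for the query complexity of minor-closed properties in graphs of bounded \emph{average} degree, without random edges, and notes that $\Omega(\sqrt n)$ queries are needed. It also conjectures that for bounded degrees, $H$-minor freeness has a one-sided tester with $\tilde O(\sqrt n)$ queries. Our second theorem settles both.

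\begin{theorem}\label{t.one}
For every minor-closed property $\cP$ there is an algorithm which makes
$$O(\eps^{-11}\sqrt n)+2^{2^{\poly(1/\eps)}}$$
degree and neighbor queries, always accepts the graphs in $\cP$, and rejects with probability at least $2/3$ every $\eps$-far graph with $m\ge\eps n$. If the degrees are known to be at most $d$, the second term can be replaced by $\poly(d/\eps)$.
\end{theorem}

The dependence on $n$ is optimal, even among two-sided testers, and some lower bound on $m$ is necessary; see Section~\ref{s.end}. For bounded degrees it is optimal among one-sided testers of $H$-minor freeness whenever $H$ contains a cycle \cite{CGRSSS}.

\subsection{Comparison to previous results}

For bounded degrees, the triply exponential bound of \cite{BSS} was improved by Hassidim, Kelner, Nguyen and Onak \cite{HKNO}, by Levi and Ron \cite{LR}, and finally to $d\cdot\poly(1/\eps)$ by Kumar, Seshadhri and Stolman \cite{KSS2}. That bound remains better than Theorem~\ref{t.main} for small $d$, but it is not sublinear when $d$ is of order $n$.

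The closest work on one-sided testing is by the same three authors \cite{KSS1}, who used $n^{1/2+o(1)}$ queries for bounded degrees. The conjectured bound $\tilde O(\sqrt n)$ was known when $H$ is a cycle, and a constant bound when $H$ is a forest \cite{CGRSSS}. The tester for cycles goes through bipartiteness testing \cite{GR99}, where the recent bound of Fei and Rubinfeld \cite{FR} is $O(\sqrt n\log n)$.

Without a degree bound, Czumaj and Sohler \cite{CS} and Esperet and Norin \cite{EN} gave constant-query testers for subgraph freeness and for monotone properties. Subgraph freeness was later treated in classes of bounded expansion \cite{AGLLR,HKMPV}. In all of these results the input is \emph{promised} to lie in a minor-closed or similar class, whereas membership in such a class is what we must test. To our knowledge, no sublinear tester for planarity of general sparse graphs was known.

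\subsection{Techniques and overview of the paper}

We replace the decomposition into small pieces by a bound on the weak coloring numbers. Section~\ref{s.crit} states three theorems about them. The first says that if a far graph is close to having small weak coloring numbers, then a local search finds a forbidden minor in it. The second provides a constant-query test for this hypothesis. The third says that the hypothesis holds with polylogarithmic parameters, unless random walks of total length $O(\sqrt n)$ trace out a clique minor. The main results are deduced in Section~\ref{s.main}, and the three theorems are proved in Sections~\ref{s.search}--\ref{s.walk}.

Several ideas are borrowed. The dichotomy between trapped and spreading walks, and the construction of a minor from colliding walks, come from \cite{KSS1}, which builds on \cite{GR99}. Discarding the heavy part of a distribution is used in \cite{KSS2}, and cutting around a random family of small sets in \cite{BSS}. We compare walks from nearby vertices by entropy increments, as in \cite{BDKY}, and we count intersections by a second moment argument of the kind used in \cite{LPS}.

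In Section~\ref{s.search} we use balls of random radius \cite{LS} and the cops-and-robber decomposition of \cite{An,HOQRS}. They are combined in a nested schedule resembling those of \cite{Dv,DS}. For minor-free graphs, polynomial bounds related to Lemma~\ref{l.reduce} are known \cite{HLMR}; we need a version in which only small minors are excluded. Lemma~\ref{l.find} is a quantitative form of results in \cite{CS,AGLLR,HKMPV}.

\section{A Coloring Criterion for Testability}\label{s.crit}

Fix a minor-closed property $\cP$ that does not contain all graphs, and fix $r\ge4$ with $K_r\notin\cP$. By the Graph Minor Theorem \cite{RS}, there is an $h$ such that every graph outside $\cP$ has a minor outside $\cP$ with at most $h$ vertices. We assume that $0<\eps\le1/2$ and $m\ge1$. We also assume that the edgeless graph on $V$ is in $\cP$, since otherwise the tester can reject at once.

A \emph{witness} is a set $X\subseteq E(G)$ with $(V,X)\notin\cP$. Any set of edges with a $K_r$ minor is a witness, and graphs in $\cP$ have no witnesses. We write $e(F)$ for the number of edges of $F$. Degrees are always taken in $G$, and we put $\vol(S)=\sum_{v\in S}\deg v$ and $\pi(v)=\deg v/2m$. The \emph{degree order} sorts $V$ by degree and breaks ties by label. The symbol $\log$ means $\log_2$.

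\begin{defi}[Weak coloring numbers]
Let $F$ be a graph with a linear order $\prec$ on its vertices, and let $s\le\infty$. Let $W_s(v)$ be the set of vertices $u$ for which $F$ has a path from $v$ to $u$, with at most $s$ edges, whose largest vertex is $u$. In particular $v\in W_s(v)$. Then $\wcol_s(F)$ is the minimum over all orders of $\max_v|W_s(v)|$.
\end{defi}

These numbers do not increase on passing to a subgraph, and $\wcol_\infty$ is the tree-depth. Van den Heuvel, Ossona de Mendez, Quiroz, Rabinovich and Siebertz \cite{HOQRS} proved that every $K_r$-minor free graph $F$ satisfies
\begin{equation}\label{e.wcol}
\wcol_s(F)\le\binom{s+r-2}{r-2}(r-3)(2s+1)=O(s^{r-1}).
\end{equation}

Our criterion is that $\log\wcol_s$ be at most a small power of $s$, after a few edges are removed.

\begin{theorem}\label{t.search}
There is a constant $c$ for which the following holds. Let $K\ge2$, and let $s$ be an integer with
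\begin{equation}\label{e.s}
s\ge\max\bigl\{(\eps^{-1}\log K)^c,\ 2^{\eps^{-c}}\bigr\}.
\end{equation}
Suppose that $G$ is $\eps$-far from $\cP$ and has a spanning subgraph $F$ with $e(F)\ge(1-\eps/2)m$ and $\wcol_s(F)\le K$. Suppose also that we have a sampler of edges of $G$ which returns each edge of $F$ with probability at least $\gamma/m$, where $0<\gamma\le1$. Then an algorithm making $(sK/\gamma)^{O(s^3)}$ sampler calls, degree queries and neighbor queries finds a witness with probability at least $0.9$.
\end{theorem}

The algorithm is not given $F$ or the order. The next two theorems supply $F$ in the two query models.

\begin{theorem}\label{t.test}
There is a constant $c'$ such that for every integer $s\ge c'/\eps$ there is a test, making $2^{O(s^4)}$ degree, neighbor and random-edge queries, with the following properties. Every $K_r$-minor free graph passes with probability at least $0.9$. Every graph that passes with probability more than $0.1$ has a spanning subgraph $F$ with $e(F)\ge(1-\eps/2)m$ and $\wcol_s(F)\le s^{c'}$.
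\end{theorem}

\begin{theorem}\label{t.walk}
There is an algorithm making $O(\eps^{-11}\sqrt n)+\poly(1/\eps)$ degree and neighbor queries such that every $G$ with $m\ge\eps n$ satisfies at least one of the following.
\begin{enumerate}
\item[(a)] With probability at least $2/3$, the edges seen by the algorithm contain a $K_r$ minor.
\item[(b)] $G$ has a spanning subgraph $F$ with $e(F)\ge(1-\eps/3)m$ and $\wcol_\infty(F)\le\poly(\eps^{-1}\log n)$. Moreover, if all degrees are at most $d$, then for some $L=\poly(d\eps^{-1}\log n)$ the components of $F$ have at most $L$ vertices, and $L$ queries from a given vertex reveal all edges of its component with probability at least $1/2$.
\end{enumerate}
\end{theorem}

\section{Proofs of the Main Results}\label{s.main}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Choose $s=2^{\poly(1/\eps)}$ so that $s\ge c'/\eps$ and \eqref{e.s} holds with $K=s^{c'}$. Run the test of Theorem~\ref{t.test}, and then the algorithm of Theorem~\ref{t.search} with random edges as the sampler. Reject if the test fails or a witness is found. This takes $2^{O(s^4)}$ queries.

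A graph in $\cP$ is accepted with probability at least $0.9$. An $\eps$-far graph either fails the test with probability at least $0.9$, or satisfies the hypotheses of Theorem~\ref{t.search}. In both cases it is rejected with probability at least $0.9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.one}]
The tester runs the algorithm of Theorem~\ref{t.walk}, followed by the search described below. It rejects only if the edges it has seen form a witness, so it is one-sided. Let $G$ be $\eps$-far with $m\ge\eps n$. In case (a) we are done. So let $F$ be as in (b), with $\wcol_\infty(F)\le K=\poly(\eps^{-1}\log n)$.

Put $\Delta=20K/\eps$. At most $2m/\Delta$ vertices have degree above $\Delta$, and each has fewer than $K$ larger neighbors in $F$. They therefore span at most $\eps m/10$ edges of $F$, which we delete. The sampler that picks a random vertex and a random neighbor returns each remaining edge with probability at least $1/(n\Delta)\ge\eps/(\Delta m)$.

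Now apply Theorem~\ref{t.search} with $\gamma=\eps/\Delta$ and the least $s$ satisfying \eqref{e.s}. With $a=2^{\poly(1/\eps)}$ and $b=\log\log(4n)$, the number of queries is at most
$$2^{(ab)^{O(1)}}\le2^{a^{O(1)}}+2^{b^{O(1)}}=2^{2^{\poly(1/\eps)}}+O(\sqrt n).$$

If the degrees are at most $d$, we search differently, using the graph $F$ of (b). Let $C$ be a large constant. If $n\le CdL/\eps^2$, we read the whole graph. Otherwise we explore the components of $O(d/\eps^2)$ random vertices as in (b). Either way the cost is $\poly(d\eps^{-1}\log n)\le O(\sqrt n)+\poly(d/\eps)$.

Call a connected graph $J$ with $2\le|V(J)|\le h$ \emph{rare} if the components of $F$ with a $J$ minor contain at most $\eps m/2^{h^2+1}$ edges in total. Deleting the edges of all components with a rare minor removes at most $\eps m/2$ edges, so the remaining graph is not in $\cP$. Hence some $H\notin\cP$ with at most $h$ vertices has no rare component. For each nontrivial component $J$ of $H$, the components of $F$ with a $J$ minor cover $\Omega(\eps^2n/d)$ vertices, and each has at most $L$ vertices. So with probability at least $2/3$ we reveal, for each nontrivial component of $H$, a different component of $F$ containing it as a minor. At least $h$ vertices lie outside these components, and they serve for the isolated vertices of $H$. Thus we have seen a witness.
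\end{proof}

\section{Proof of Theorem~\ref{t.search}}\label{s.search}

We show that $F$ has many small witnesses, and then that one of them can be found. The first part rests on the following lemma.

\begin{lemma}\label{l.reduce}
There is a constant $c_0$ with the following property. Let $0<\delta\le1/2$, $K\ge2$ and $t=(\delta^{-1}\log K)^{c_0}$, and suppose that $\wcol_t(F)\le K$. Then either some set of at most $t$ edges of $F$ has a $K_r$ minor, or deleting at most $\delta e(F)$ edges of $F$ leaves a graph with $\wcol_\infty\le t$.
\end{lemma}

For the second part we use an \emph{exploration} of $4s^2$ steps. In each step, with probability $1/2$ we call the sampler. Otherwise we choose a uniformly random vertex among the endpoints of the edges seen so far, if there are any, and query a uniformly random neighbor of it.

\begin{lemma}\label{l.find}
Let $s,K\ge2$ and $0<\gamma\le1$. Suppose that $\wcol_s(F)\le K$, that $F$ contains at least $\gamma m$ disjoint witnesses of at most $s$ edges each, and that the sampler returns each edge of $F$ with probability at least $\gamma/m$. Then the exploration sees a witness with probability at least $(\gamma/sK)^{O(s^3)}$.
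\end{lemma}

We postpone both proofs and deduce the theorem. In a graph with $\wcol_\infty\le t$, every path has fewer than $2^t$ vertices. Indeed, the largest vertex of the path lies in $W_\infty(v)$ for every $v$ on it, so we may remove that vertex and use induction on the two remaining parts. In a model of a minor with at most $h$ vertices, each branch set can be taken to be a union of at most $h$ paths. Hence a graph outside $\cP$ with $\wcol_\infty\le t$ has a witness with at most $h^22^{t+1}$ edges.

Take a maximal family of disjoint witnesses of at most $s$ edges in $F$, and remove their edges to get $F'$. We claim that $F'$ can be brought into $\cP$ by deleting at most $\eps m/4$ edges.

Apply Lemma~\ref{l.reduce} to $F'$ with $\delta=\eps/8$, and let $t_1$ be the resulting value of $t$. By \eqref{e.s} we have $t_1\le s$ if $c$ is large. As $F'$ has no witness of this size, we obtain a subgraph with $\wcol_\infty\le t_1$. Let $c_1$ be a large constant. As long as $t_i\ge\eps^{-c_1}$, apply the lemma again with $K=t_i$ and $\delta=\eps/(16\log t_i)$. This gives a subgraph with
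$$\wcol_\infty\le t_{i+1}=(16\eps^{-1}\log^2t_i)^{c_0}\le\sqrt{t_i}.$$
These values of $\delta$ at least double at each step, so their sum is at most $\eps/8$. The final graph has $\wcol_\infty\le\eps^{-c_1}$. If it were not in $\cP$, it would have a witness with at most $h^22^{\eps^{-c_1}+1}\le s$ edges. This proves the claim.

Since $G$ is $\eps$-far, the family covers more than $\eps m/4$ edges. It thus has at least $\eps m/(4s)$ members. We now use Lemma~\ref{l.find} with $\min\{\gamma,\eps/(4s)\}$ in place of $\gamma$, and repeat the exploration $(sK/\gamma)^{O(s^3)}$ times. \qed

\begin{proof}[Proof of Lemma~\ref{l.reduce}]
Assume that no set of at most $t$ edges has a $K_r$ minor. We describe a random process that deletes each edge with probability at most $\delta$.

\medskip\noindent\emph{Partitions.} Let $0<\sigma\le1/2$ be such that $D=\lceil\sigma^{-1}\ln(2K/\sigma)\rceil\le t$. We claim that every subgraph of $F$ has a random partition into \emph{clusters}, each inducing a graph of radius at most $D$ around a \emph{center}, in which each edge is cut with probability at most $2\sigma$.

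Use an order with $|W_t(v)|\le K$ for all $v$. Repeatedly take the largest remaining vertex $z$, and remove the ball around $z$ in the remaining graph. Its radius $R\le D$ is chosen independently, with $\P[R\ge a]=(1-\sigma)^a$ for $0\le a\le D$. Suppose that both ends of an edge $uv$ remain, and that the nearer end is at distance $a$ from $z$. The ball cuts $uv$ only if $R=a$. If $a<D$, this has $\sigma$ times the probability that the ball takes an end of $uv$, and the latter event happens for at most one ball. If $a=D$, then $z\in W_D(u)\cup W_D(v)$. So $uv$ is cut with probability at most $\sigma+2K(1-\sigma)^D\le2\sigma$.

\medskip\noindent\emph{The process.} Put $N_1=1$, and for $1\le j\le r$ put
$$\delta_j=\frac{\delta}{4r^2N_j^2},\qquad D_j=\lceil\delta_j^{-1}\ln(2K/\delta_j)\rceil,\qquad N_{j+1}=N_jD_j.$$
All $N_j$ and $D_j$ are at most $(\delta^{-1}\log K)^{O(1)}$. We choose $c_0$ so that $t\ge2r^2N_{r+1}$.

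At first all vertices are alive. In a \emph{round of level $j$} we partition the graph of living vertices and uncut edges with $\sigma=\delta_j$, and we cut the edges between clusters. Then we kill a connected set, called a \emph{bag}, in each cluster $C$. An earlier bag is \emph{active} for $C$ if it was taken from a cluster containing $C$ and is joined to $C$ by an edge of $F$. The bag of $C$ consists of the center and, for each active bag, a shortest path in $C$ from the center to a neighbor of that bag.

Any two bags active for $C$ are adjacent, since the earlier one was active when the later one was chosen. If some cluster had $r-1$ active bags, the first such cluster would give a $K_r$ minor with at most $r^2D_r+r^2\le t$ edges. So every cluster has at most $r-2$ active bags, and every bag has at most $rD_r$ vertices.

A \emph{phase of level $r$} is one round of level $r$. For $j<r$, a \emph{phase of level $j$} is one round of level $j$ followed by $D_j$ phases of level $j+1$. We run one phase of level $1$, which contains $N_j$ rounds of level $j$. We then delete all cut edges and all edges at surviving vertices.

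Order the vertices so that those killed earlier are larger and the survivors are smallest. In the resulting graph, every $u\in W_\infty(v)\setminus\{v\}$ lies in the bag taken from the cluster of $v$ in some round. There are at most $rN_r$ rounds, so $\wcol_\infty\le1+r^2N_rD_r\le t$. A given edge is cut with probability at most $\sum_j2N_j\delta_j\le\delta/2$. It remains to show that a given vertex $v$ survives with probability at most $\delta/4$.

\medskip\noindent\emph{Survival.} For each phase of level $j<r$ that begins with $v$ alive, choose after its first round a path $Q_j$ of length at most $D_j$, in the cluster of $v$ in that round, from $v$ to the center. The probability that some such path has an edge cut in a later round of its own phase is at most
$$\sum_{j<i\le r}N_jD_j\,\frac{N_i}{N_j}\,2\delta_i\le\sum_{j<i\le r}2N_i^2\delta_i\le\frac\delta4.$$
Suppose that this does not happen and that $v$ survives. We derive a contradiction.

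Consider any moment of a phase of level $j$ after its first round. Let $x_j$ be the first dead vertex of $Q_j$, let $B_j$ be its bag, and let $\ell_j\in[1,D_j]$ be the number of vertices before it. The part of $Q_j$ up to $x_j$ was alive and uncut when $x_j$ was killed. So $B_j$ was taken from the cluster of $v$ during this phase. Also, $B_j$ is active for the cluster of $v$ in the next round of the phase, if there is one. Note that $B_j$ changes only when $\ell_j$ decreases.

We claim that if the bags $B_1,\dots,B_{j-1}$ of the enclosing phases are distinct at the start of a phase of level $j$, then one of $\ell_1,\dots,\ell_{j-1}$ decreases during that phase. We use downward induction on $j$. For $j=r$ the hypothesis cannot hold, as it gives $r-1$ active bags. Let $j<r$, and suppose that none of these numbers decreases. Then $B_1,\dots,B_{j-1}$ stay fixed and are older than the phase, so $B_j$ always differs from them. By induction, $\ell_j$ decreases in each of the $D_j$ phases of level $j+1$, which is impossible. This proves the claim, and for $j=1$ the claim is a contradiction.
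\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.find}]
Fix an order with $|W_s(v)|\le K$ for all $v$. Each given witness is the image of an order-preserving embedding $\phi$ of a graph $J$ without isolated vertices, whose vertex set is an initial segment of $[2s]$. There are at most $(4s^2)^s$ possible graphs $J$, and we keep only the embeddings of the most frequent one.

Let $Q=8s^2K$. Independently for each vertex of $G$, give it each color $a\in V(J)$ with probability $1/Q$, and otherwise leave it uncolored. Keep $\phi$ if every $\phi(a)$ has color $a$ and all other vertices of $\bigcup_aW_s(\phi(a))$ are uncolored. This has probability at least $Q^{-2s}/2$. Fix a coloring that keeps at least $\gamma'm$ embeddings, where $\gamma'=(\gamma/sK)^{O(s)}$.

While some vertex $u$ is used by at least one, but fewer than $\gamma'\deg(u)/4$, of the embeddings, discard those embeddings. At least $\gamma'm/2$ remain, and only these are considered from now on.

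Let $u$ be a used vertex of color $a$, and let $ab\in E(J)$. A \emph{legal step from $u$ towards $b$} reveals an edge $\phi(a)\phi(b)$ for some embedding with $\phi(a)=u$. The embeddings are edge-disjoint. So once $u$ has been seen, the next step of the exploration is such a step with probability at least $\gamma'/(64s^2)$.

For $a\in V(J)$, let $J_a$ be the component of $a$ in $J[\{1,\dots,a\}]$, and let $N_a$ be the set of vertices outside $J_a$ with a neighbor in $J_a$. If $x\in J_a$ and $b\in N_a$, then $\phi(b)$ is the unique vertex of color $b$ in $W_s(\phi(x))$. Hence
\begin{equation}\label{e.agree}
\text{two embeddings that agree at some vertex of $J_a$ agree on all of $N_a$.}
\end{equation}
The components of $J_a-a$ have the form $J_{a'}$, and we call these $a'$ the \emph{children} of $a$. They satisfy $a\in N_{a'}\subseteq N_a\cup\{a\}$.

We now choose embeddings $\phi_a$ from the top down, so that $\psi(a):=\phi_a(a)$ has been seen and $\phi_a=\psi$ on $N_a$. If $a$ is the largest vertex of a component of $J$, then $N_a=\emptyset$. In this case one sampler call returns an edge at $\phi(a)$, for some $\phi$, with probability at least $\gamma\gamma'/2$, and we let $\phi_a=\phi$.

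Given $\phi_a$ and a child $a'$, take a path $a,b_1,\dots,b_l=a'$ with all $b_i\in J_{a'}$. Starting from $\psi(a)$, make consecutive legal steps towards $b_1,\dots,b_l$. The first step uses an embedding that agrees with $\phi_a$ at $a$, and so on $N_{a'}$ by \eqref{e.agree}. The embeddings of two consecutive steps agree at some $b_i$, and so on $N_{a'}$. The last embedding therefore serves as $\phi_{a'}$.

Finally, if $ab\in E(J)$ and $b>a$, then $b\in N_a$. By \eqref{e.agree}, a legal step from $\psi(a)$ towards $b$ reveals $\psi(a)\psi(b)$. The colors make $\psi$ injective, so we have seen a copy of $J$, which is a witness. We used at most $4s^2$ steps, each succeeding with probability at least $(\gamma/sK)^{O(s)}$.
\end{proof}

\section{Proof of Theorem~\ref{t.test}}\label{s.test}

Suppose that each vertex $v$ has a list $R(v)\subseteq V$. A walk $x_0,\dots,x_j$ is \emph{guarded} if one of its vertices lies in $R(x_0)\cap R(x_j)$. In this section a \emph{random walk} is a simple random walk whose length is uniform in $\{1,\dots,s\}$. When it starts from $\pi$, that is, from an endpoint of a random edge, its law is invariant under reversal. Let $U(R)$ be the probability that this stationary walk is unguarded.

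Let $K_0$ be the bound in \eqref{e.wcol}, and put
$$k=4K_0,\qquad T=s^2,\qquad M=k2^T,\qquad \eta=200\cdot2^{-T},\qquad\Lambda=Tk(s+1).$$

\medskip\noindent\emph{The test.} Start with empty lists $R_0$. To define $R_{i+1}(v)$, sample $M$ independent random walks from $v$. Take the first $k$ of them that are not guarded by $R_i$, or all such walks if there are fewer, and add their vertices to $R_i(v)$. Thus $|R_T(v)|\le\Lambda$. The test samples $\lceil3/\eta\rceil$ stationary walks and passes if all of them are guarded by $R_T$.

Lists are computed only when needed, and are then stored. One list $R_{i+1}(v)$ requires $M$ walks and at most $M+1$ lists $R_i$. So the test makes $O(Ms)^T/\eta=2^{O(s^4)}$ queries.

\medskip\noindent\emph{Minor free graphs pass.} Take an order with $|W_s(v)|\le K_0$ for all $v$. The largest vertex of a walk, which we call its \emph{top}, lies in $W_s$ of both ends. Condition on $R_i$ and fix $v$. Let $a_z$ be the probability that a random walk from $v$ is unguarded and has top $z$, and let $a=\sum_za_z$.

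Extend the $M$ samples to an infinite sequence. A vertex $z$ with $a_z>0$ is added to the list of $v$ unless the first unguarded walk with top $z$ comes after position $M$, or after $k$ other unguarded walks. So the probability that a fresh walk from $v$ is unguarded by $R_i$ and has its top outside $R_{i+1}(v)$ is at most
$$\sum_{z:\,a_z>0}a_z\bigl[(1-a_z)^M+(1-a_z/a)^k\bigr]\le\frac{K_0}M+\frac{aK_0}k.$$
A walk that is unguarded by $R_{i+1}$ suffers this event at one of its two ends. By reversibility,
$$\E\,U(R_{i+1})\le\tfrac12\E\,U(R_i)+2K_0/M.$$
Hence $\E\,U(R_T)\le2^{-T}+4K_0/M=\eta/100$, and the test passes with probability at least $0.9$.

\medskip\noindent\emph{Graphs that pass.} If the test passes with probability more than $0.1>e^{-3}$, then there are lists $R$ of size at most $\Lambda$ with $U(R)\le\eta$. We construct $F$ from them, using the degree order. Put
$$\beta=\eps/12,\qquad K_1=\Lambda^2/\beta,\qquad\theta=\beta/(sK_1).$$
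Since $s\ge c'/\eps$, both $K_1$ and $1/\theta$ are $s^{O(1)}$. For large $c'$ we therefore have $K_1+1\le s^{c'}$ and $\eta\le\beta\theta^s/s^2$.

Let $\nu(z)$ be the number of $y\succeq z$ with $z\in R(y)$. Then
$$\sum_z\nu(z)\deg z\le\sum_y|R(y)|\deg y\le2m\Lambda,$$
so $Z=\{z:\nu(z)>\Lambda/\beta\}$ has volume at most $2\beta m$. Let $L(v)$ be the set of $y$ for which some $z\in(R(v)\cap R(y))\setminus Z$ satisfies $z\preceq y$. Then $|L(v)|\le K_1$. A guarded walk from $v$ that avoids $Z$ and ends at its top $y$ has $y\in L(v)$.

Let $g_j(v,y)$ be the probability that the $j$-step simple random walk from $v$ avoids $Z$, ends at $y$ and has top $y$. For $v\notin Z$, $y\succeq v$ and $j\ge1$,
\begin{equation}\label{e.rec}
g_j(v,y)\deg v=\sum_{u\sim v}g_{j-1}(u,y).
\end{equation}
For $1\le j\le s$, let $B_j(v)$ be the set of $y\succeq v$ such that $y\notin L(v)$ or $g_j(v,y)<\theta^j$. Call an oriented edge $(v,u)$ with $v\notin Z$ \emph{$j$-bad} if $g_{j-1}(u,y)\ge\theta^{j-1}$ for some $y\in B_j(v)$.

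The stationary walk of length $j$ is unguarded with probability at most $s\eta$. So by \eqref{e.rec}, the number of $j$-bad edges is at most
$$\theta^{1-j}\sum_v\deg v\sum_{y\in B_j(v)}g_j(v,y)\le2m\,\theta^{1-j}(s\eta+K_1\theta^j)\le\frac{4\beta m}s.$$
Let $F$ be obtained by deleting the edges at $Z$ and all bad edges. We have deleted at most $6\beta m=\eps m/2$ edges.

Suppose that $F$ has a path of length $j\in[1,s]$ from $v$ to its top $y$. We claim that $g_j(v,y)\ge\theta^j$ and $y\in L(v)$. If $u$ is the second vertex of the path, then $g_{j-1}(u,y)\ge\theta^{j-1}$, trivially for $j=1$ and by induction otherwise. As $(v,u)$ is not $j$-bad, $y\notin B_j(v)$, which is the claim. Thus $W_s(v)\subseteq L(v)\cup\{v\}$, and $\wcol_s(F)\le s^{c'}$. \qed

\section{Proof of Theorem~\ref{t.walk}}\label{s.walk}

We ignore isolated vertices of $G$. For $D$ a power of two, let $G_D$ be the subgraph induced by the vertices of degree at most $D$, and let $T_D=\{v:D/2<\deg v\le D\}$. The \emph{$D$-walk} stays in place with probability $1/2$. Otherwise it picks a random edge of $G$ at the current vertex, and crosses it if that edge belongs to $G_D$.

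Its transition matrix $P$ is reversible with respect to $\pi$ and positive semidefinite. The densities $q_j(x,y)=P^j(x,y)/\deg y$ are symmetric in $x$ and $y$. Since $\sum_z\deg(z)P^a(z,y)=\deg y$, we have for all $j,a\ge0$, $\theta>0$ and $\deg y\le D$,
\begin{equation}\label{e.max}
\P_x\bigl[q_j(x,X_j)<\theta,\ X_{j+a}=y\bigr]\le\theta D.
\end{equation}

For each $D$ and each integer $k\ge2$, the next lemma selects a time $j_k\in[k,2k)$. Call $y$ \emph{$k$-heavy for $x$} if $q_{j_k}(x,y)\ge k^{-6}/D$. Call $x\in T_D$ \emph{$k$-trapped} if the $D$-walk from $x$ is at a vertex that is $k$-heavy for $x$ at time $j_k$ with probability at least $k^{-1/10}$.

\begin{lemma}\label{l.cut}
One can choose $j_k$ and delete $O(k^{-1/4}m)$ edges of $G_D$ so that every component with an edge and a $k$-trapped vertex lies in a set of the form
$$S_y=\{v:q_{j_k}(v,y)>k^{-6}/(2D)\}.$$
\end{lemma}

Note that $\vol(S_y)\le2k^6D$, because $\sum_v\deg(v)q_j(v,y)=1$.

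\medskip\noindent\emph{Parameters.} Let $D_0$ be the largest power of two, possibly with negative exponent, that is at most $\eps m/(10n)$. Put $D_i=2^iD_0$ for $i\ge1$. Then $|T_{D_i}|\le80n/(\eps2^i)$, and $T_{D_i}$ is empty for $i>I:=\log(40n/\eps^2)$.

Let $k_i$ be the least power of two that is at least $(Ai/\eps)^8$, where $A$ is a large constant. Let $t$ be the least power of two that is at least $(\eps^{-1}\log n)^{c_2}$, where the constant $c_2$ is large compared with $A$ and $r$. Put $w=t^2$. Then $t\ge k_i$ for all $i\le I$. The \emph{scales} for $i$ are the powers of two in $[k_i,w]$. Let $U_i$ be the set of vertices of $T_{D_i}$ that are not $k$-trapped for any of these scales.

\medskip\noindent\emph{The algorithm.} Let $N=\lceil C\eps^{-10}\sqrt n/w\rceil+t$, with $C$ a large constant. A \emph{trial} from a vertex $v$ uses $D$-walks, where $v\in T_D$. It runs $r$ independent walks of length $2t$ from $v$, ending at $u_1,\dots,u_r$. Then, for each ordered pair $\alpha\ne\beta$ in $[r]$, it runs a \emph{bundle} of $N$ independent walks of length $4w$ from $u_\alpha$.

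\begin{lemma}\label{l.collide}
Suppose that $\pi(U_i)\ge\eps/(100i^2)$, and let $v$ be drawn from $\pi$ conditioned on $U_i$. Then the trial from $v$ sees a $K_r$ minor with probability $\Omega(1)$.
\end{lemma}

The algorithm makes $O(1/\eps)$ trials, from independent vertices with a distribution that is pointwise at least $\pi/2$. These are produced as follows. By a theorem of Feige \cite{Fe}, if $m\ge\eps n$ then $O(\sqrt{n/\eps})$ degree queries estimate $m$ within a factor of $3$, with probability $0.99$. So we can choose an integer $b$ with $2\sqrt m\le b=O(\sqrt m)$.

Following Eden and Rosenbaum \cite{ER}, pick $x\in V$ and $j\in[b]$ uniformly, and if $j\le\deg x\le b$, toss a coin. On heads output $x$. On tails output the $j$th neighbor of $x$, provided that its degree exceeds $b$. At most $b/2$ vertices have degree above $b$, so each $v$ is output with probability between $\deg(v)/(4nb)$ and $\deg(v)/(2nb)$. Thus $O(\eps^{-3/2}\sqrt n)$ attempts give enough vertices with probability $0.99$, and we make no more attempts than that. The total number of queries is
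$$O(\eps^{-11}\sqrt n+t^3/\eps)=O(\eps^{-11}\sqrt n)+\poly(1/\eps).$$

\medskip\noindent\emph{The two cases.} Suppose first that $\sum_i\vol(U_i)>\eps m/10$. The sets $U_i$ with $\pi(U_i)\ge\eps/(100i^2)$ then have total measure at least $\eps/40$. By Lemma~\ref{l.collide}, each trial succeeds with probability $\Omega(\eps)$, and (a) holds.

Otherwise, delete the edges at $\bigcup_iU_i$ and at vertices of degree at most $D_0$. For each $i\le I$ and each of its scales, delete also the edges given by Lemma~\ref{l.cut}. For large $A$, the resulting graph $F$ misses at most
$$\eps m/5+\sum_iO(k_i^{-1/4}m)\le\eps m/3$$
edges. Use the degree order. The vertices of $T_{D_i}\cap W_\infty(v)$ other than $v$ lie in the component of $v$ in $F\cap G_{D_i}$, and each of them is trapped at some scale. If there are any, that component has volume at most $2w^6D_i$, so there are at most $4w^6$ of them. Hence $\wcol_\infty(F)\le1+4Iw^6$.

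Now let the degrees be at most $d$, and take a component of $F$ with an edge. Its largest vertex lies in some $T_D$ with $D<2d$ and is $k$-trapped for some $k\le w$. So the component lies in a set $S_y$ and has at most $4dw^6$ vertices. For $x,x'\in S_y$ we have
$$P^{2j_k}(x,x')\ge P^{j_k}(x,y)P^{j_k}(y,x')\ge(4dw^6)^{-2}.$$
Therefore $\poly(dw)$ walks of length $4w$ from $x$, for each of the $O(\log(2d))$ possible values of $D$, visit the whole component with probability at least $1/2$. Querying all neighbors of the visited vertices then reveals its edges. This gives (b). \qed

\begin{proof}[Proof of Lemma~\ref{l.cut}]
Let $\theta=k^{-6}/D$ and $\mathcal I=[\theta/2,2/D]$. Let $\Psi$ be the convex function with $\Psi(0)=\Psi'(0)=0$ whose second derivative is $1/\tau$ for $\tau\in\mathcal I$ and $0$ elsewhere. Then $0\le\Psi(\tau)\le\tau\ln(4k^6)$ for $\tau\ge0$, and so
$$\mathcal E_j:=\sum_{y,v}\deg(y)\deg(v)\Psi(q_j(v,y))\in[0,\,2m\ln(4k^6)].$$
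Choose $j=j_k\in[k,2k)$ with $\mathcal E_j-\mathcal E_{j+1}\le2m\ln(4k^6)/k$, and write $f_y=q_j(\cdot,y)$. Then $Pf_y=q_{j+1}(\cdot,y)$.

For any $f\ge0$, the value $Pf(v)$ is an average over the edges $uv$ of $G$. The term for $uv$ is $(f(u)+f(v))/2$ if $uv\in E(G_D)$, and $f(v)$ otherwise. Jensen's inequality gives
$$\sum_v\deg(v)\bigl[\Psi(f(v))-\Psi(Pf(v))\bigr]\ge\sum_{uv\in E(G_D)}\Bigl[\Psi(f(u))+\Psi(f(v))-2\Psi\Bigl(\frac{f(u)+f(v)}2\Bigr)\Bigr].$$
If $f(u),f(v)$ are the numbers $a<a'$, the bracket on the right equals
$$\int_a^{a'}\Psi''(\tau)\min\{\tau-a,\,a'-\tau\}\,d\tau\ge\frac{\ell^2}{4a'},$$
where $\ell$ is the length of $[a,a']\cap\mathcal I$. Write $\ell_y(uv)$ for this length when $f=f_y$. With sums over $uv\in E(G_D)$, and reading $0/0$ as $0$, we get
$$\sum_{y,uv}\deg(y)\frac{\ell_y(uv)^2}{f_y(u)+f_y(v)}\le\frac{8m\ln(4k^6)}k,\qquad\sum_{y,uv}\deg(y)\bigl(f_y(u)+f_y(v)\bigr)\le2m.$$
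By Cauchy--Schwarz, $\sum_{y,uv}\deg(y)\ell_y(uv)\le4m\sqrt{\ln(4k^6)/k}$.

Independently for each $y$, choose levels $\tau\in\mathcal I$ by a Poisson process of rate $k^{1/5}\deg y$. For each chosen pair $(y,\tau)$, delete the edges of $G_D$ that leave $\{f_y>\tau\}$, which is a subset of $S_y$. The expected number of these edges is $O(k^{-3/10}m\sqrt{\ln k})=O(k^{-1/4}m)$.

If $x$ is $k$-trapped, then $f_y(x)\le1/\deg x<2/D$ for all $y$. The number of chosen sets containing $x$ is thus Poisson, with mean at least
$$k^{1/5}\sum_{y:\,f_y(x)\ge\theta}\deg(y)\bigl(f_y(x)-\theta/2\bigr)\ge k^{1/10}/2.$$
Delete also the edges at the $k$-trapped vertices that lie in no chosen set. Their expected number is at most $2m\exp(-k^{1/10}/2)=O(k^{-1/4}m)$. Some outcome of the random choices is then as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.collide}]
Write $D=D_i$, $T=T_D$, $U=U_i$ and $\rho=\pi(U)$. Since $\rho\ge\eps/(100I^2)$, a large $c_2$ makes $t$ exceed any given constant power of $2\rho^{-1}\log n$. We use this without further comment. Let
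$$p_\alpha=\frac1w\sum_{a=w}^{2w-1}P^a(u_\alpha,\cdot),$$
and let $\kappa_{\alpha\beta}$ be the probability, given $u_\alpha$ and $u_\beta$, that independent walks of length $4w$ from these two vertices share a vertex.

\medskip\noindent\emph{Step 1: the starting points.} We claim that with probability at least $1/2$, all pairs $\alpha\ne\beta$ satisfy
\begin{equation}\label{e.nice}
\kappa_{\alpha\beta}\le1/t\qquad\text{and}\qquad\sum_{x\in U}\min\{p_\alpha(x),p_\beta(x)\}\ge\rho/8.
\end{equation}

The vertex $v$ is not $t$-trapped. So the event $\mathcal A$ that the walk leading to $u_\alpha$ is at a vertex that is not $t$-heavy for $v$ at time $j_t$ has probability at least $1-t^{-1/10}$. By \eqref{e.max}, $\E[\kappa_{\alpha\beta}1_{\mathcal A}]\le(4w+1)^2t^{-6}\le25t^{-2}$. Thus the first inequality fails for some pair with probability at most $r^2(t^{-1/10}+25/t)\le1/8$.

Let $\bar P=\frac1w\sum_{a=w}^{2w-1}P^{2t+a}$ and $B=\{x\in U:\bar P(x,U)<\rho/4\}$. As $\bar P$ is positive semidefinite and fixes the constants,
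$$\pi(B)^2\le\langle1_B,\bar P1_B\rangle_\pi\le\pi(B)\rho/4.$$
Hence $\bar P(v,U)\ge\rho/4$ with probability at least $3/4$.

For the stationary walk, put $H_a=H(X_a\mid X_0)\le\ln n$. The increments $H_{a+1}-H_a=I(X_1;X_{a+1}\mid X_0)$ are non-increasing, by the data processing inequality. So for $a\ge w$,
$$I(X_{2t};X_{2t+a}\mid X_0)=H_{2t+a}-H_a\le\frac{2t\ln n}w=\frac{2\ln n}t.$$
By Pinsker's inequality and convexity, if $v$ were drawn from $\pi$, the expected total variation distance between $p_\alpha$ and $\bar P(v,\cdot)$ would be at most $\sqrt{(\ln n)/t}$. Conditioning on $U$ costs a factor $1/\rho$. So with probability at least $7/8$, all $r$ of these distances are at most $\rho/16$. Together with $\bar P(v,U)\ge\rho/4$, this gives the second inequality in \eqref{e.nice}. From now on we fix $u_1,\dots,u_r$ satisfying \eqref{e.nice}.

\medskip\noindent\emph{Step 2: one pair of bundles.} Fix $\alpha\ne\beta$, and write $p=p_\alpha$ and $p'=p_\beta$. For a walk $X$, let $\chi_a(X)$ be the indicator that $X_a\in U$ and that, for every scale $k$, the vertex $X_{a+j_k}$ is not $k$-heavy for $X_a$. Given $X_a=x\in U$, this has probability at least $1-\sum_kk^{-1/10}\ge1/2$.

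For $x\in U$ put
$$\Gamma(x,y)=\sum_{l=0}^{w-1}\P_x[\chi_0(X)=1,\ X_l=y].$$
As a function of $y$, each summand has $\ell_1$-norm at most $1$. If $l\ge2k_i$, there is a scale $k$ with $l/4<k\le l/2$, and by \eqref{e.max} the summand is at most $(4/l)^6$ everywhere. Its $\ell_2$-norm is then at most $(4/l)^3$. Summing over $l$,
\begin{equation}\label{e.green}
\sum_y\Gamma(x,y)^2\le9k_i^2\qquad(x\in U).
\end{equation}

Let $U'$ be the set of $x\in U$ with $\max\{p(x),p'(x)\}\ge\rho/(16|T|)$. Put $\omega=1/\max\{p,p'\}$ on $U'$ and $\omega=0$ elsewhere. For independent walks $X$ from $u_\alpha$ and $Y$ from $u_\beta$, of length $4w$, define
$$Z(X,Y)=\sum_{a,b=w}^{2w-1}\omega(X_a)\,1_{\{X_a=Y_b\}}\,\chi_a(X)\,\chi_b(Y).$$
By \eqref{e.nice} and the definition of $\omega$,
\begin{equation}\label{e.first}
\E Z\ge\frac{w^2}4\sum_{x\in U'}\min\{p(x),p'(x)\}\ge\frac{w^2\rho}{64},\qquad\E[Z\mid X]\le w^2,\qquad\E[Z\mid Y]\le w^2.
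\end{equation}

Expand $Z^2$ as a sum over pairs $(a,b)$ and $(a',b')$. By symmetry we may assume $a\le a'$ at the cost of a factor $2$. Separate the cases $b\le b'$ and $b>b'$, and on each walk keep only the factor $\chi$ at the earlier time. The Markov property gives
$$\E Z^2\le2w^2\sum_{x,y\in U'}\omega(x)\omega(y)\,p(x)\Gamma(x,y)\bigl[p'(x)\Gamma(x,y)+p'(y)\Gamma(y,x)\bigr].$$
For the first term, use $\omega(y)\le16|T|/\rho$ and $\sum_x\omega(x)p(x)p'(x)\le1$. For the second, use $\omega p\le1$, $\omega p'\le1$ and $2\Gamma(x,y)\Gamma(y,x)\le\Gamma(x,y)^2+\Gamma(y,x)^2$. With \eqref{e.green} we obtain $\E Z^2=O(w^2k_i^2|T|/\rho)$.

Let $\Sigma$ be the sum of $Z(X,Y)$ over the $N^2$ pairs with $X$ in the bundle $(\alpha,\beta)$ and $Y$ in the bundle $(\beta,\alpha)$. Terms that share no walk are independent, so \eqref{e.first} gives $\operatorname{Var}\Sigma\le N^2\E Z^2+2N^3w^4$. Since $k_i^2|T|/\rho^3=O(\eps^{-20}i^{22}2^{-i}n)=O(\eps^{-20}n)$, we have for large $C$
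$$\frac{\operatorname{Var}\Sigma}{(\E\Sigma)^2}=O\Bigl(\frac{k_i^2|T|}{\rho^3N^2w^2}+\frac1{N\rho^2}\Bigr)\le\frac18.$$
Thus the event $\Sigma\ge\E\Sigma/2$ has probability at least $1/2$.

On this event, select a pair $(X^{\alpha\beta},X^{\beta\alpha})$ from the two bundles with probability proportional to $Z$. These two walks intersect. For any set $\mathcal B$ of walks, \eqref{e.first} shows that
\begin{equation}\label{e.dom}
\P\bigl[X^{\alpha\beta}\in\mathcal B\bigm|\Sigma\ge\E\Sigma/2\bigr]\le\frac{4\,\E[Z\,1_{\{X\in\mathcal B\}}]}{\E Z}\le\frac{256}\rho\,\P[X\in\mathcal B],
\end{equation}
and likewise for $X^{\beta\alpha}$.

\medskip\noindent\emph{Step 3: the minor.} Different unordered pairs $\{\alpha,\beta\}$ use independent bundles. With probability at least $2^{-r^2}$ the event of Step 2 occurs for all of them, and we condition on this. If $\alpha\ne\alpha'$ and $\{\alpha,\beta\}\ne\{\alpha',\beta'\}$, then by \eqref{e.dom} and \eqref{e.nice} the walks $X^{\alpha\beta}$ and $X^{\alpha'\beta'}$ intersect with probability at most $(256/\rho)^2/t$. So with probability at least $1/2$, no such intersection occurs.

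In that case $u_\alpha$ does not lie on $X^{\beta\alpha}$, because it lies on $X^{\alpha\beta'}$ for a third index $\beta'$. For $\alpha<\beta$, stop $X^{\alpha\beta}$ just before its first visit to $X^{\beta\alpha}$, and keep all of $X^{\beta\alpha}$. For each $\alpha$, take the union of the resulting walks from $u_\alpha$. These $r$ sets are connected, disjoint and pairwise adjacent, through edges seen by the trial. They form a $K_r$ minor.
\end{proof}

\section{Concluding Remarks and Open Problems}\label{s.end}

\begin{enumerate}
\item The hidden clique example of \cite{BSS} shows that Theorem~\ref{t.one} is optimal in $n$ for every minor-closed $\cP$ that contains all edgeless graphs but not all graphs. Compare the edgeless graph with a clique on $\lceil2\sqrt n\rceil$ randomly chosen vertices, all other vertices being isolated. The latter graph has at least $n$ edges, and by \eqref{e.wcol} with $s=1$ its $K_r$-minor free subgraphs have $O(\sqrt n)$ edges. So it is $1/2$-far for large $n$, but $o(\sqrt n)$ degree and neighbor queries are unlikely to touch the clique. In particular, Theorem~\ref{t.main} is false without random edges. A clique of constant size shows in the same way that Theorem~\ref{t.one} needs a lower bound on $m$.

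\item Our bounds are optimal in $n$, but for unbounded degrees we have not obtained polynomial dependence on $1/\eps$. One exponential comes from the length of paths in graphs of tree-depth $\poly(1/\eps)$. The other comes from Lemma~\ref{l.find} and from the recursion in Section~\ref{s.test}.

\begin{problem}
Can every minor-closed property, or at least planarity, be tested in arbitrary graphs with $\poly(1/\eps)$ degree, neighbor and random-edge queries?
\end{problem}

\item We have not tried to optimize the factor $\eps^{-11}$ in Theorem~\ref{t.one}. It would be interesting to know the correct exponent, even for bounded degrees.
\end{enumerate}

\end{document}
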